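\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\area}{area}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
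\theoremstyle{remark}
\newtheorem*{remark*}{\bf Remark}

\begin{document}

\title[The non-self-adjoint Anderson--Bernoulli model]{The density of states of the non-self-adjoint Anderson--Bernoulli model in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $J$ be the discrete Schr\"odinger operator on $\bbZ^d$ with a bounded, independent, identically distributed complex potential. We prove that the eigenvalue distributions of its finite sections converge to the Brown measure of $J$. The dimension is arbitrary and no regularity of the single-site law is required; in particular, the potential may take just two values. The Laplacian can be replaced by any bounded ergodic complex symmetric operator of finite range. The proof passes to a self-adjoint block matrix and estimates the local spectral measures of $\abs{J-z}$ near the origin. It uses neither transfer matrices nor unique continuation.
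\end{abstract}

\maketitle

\section{Overview and background}

\subsection{Overview}
The \emph{non-self-adjoint Anderson model} is the operator
\begin{equation}
(Ju)(x)=\sum_{\abs{y-x}=1}u(y)+b_xu(x), \quad u\in\ell^2(\bbZ^d),
\label{a1}
\end{equation}
where the $b_x$ are bounded, independent and identically distributed complex random variables. When they take two values, say $\pm\ii$, one speaks of the \emph{Anderson--Bernoulli model}. For a finite set $\Lambda\subset\bbZ^d$, let $J_\Lambda$ be the submatrix of $J$ with rows and columns in $\Lambda$. Let $\rho_\Lambda$ be the probability measure that puts the mass $1/\abs{\Lambda}$ at each eigenvalue of $J_\Lambda$, counted with algebraic multiplicity.

The first question about such a model is whether it has a density of states: \emph{does $\rho_\Lambda$ converge as $\Lambda$ grows?} For $d=1$, when $J$ is a Jacobi matrix, Goldsheid and Khoruzhenko \cite{GK} proved that it does, with no regularity assumption on the law of $b_x$. Their argument rests on products of random $2\times2$ matrices. For $d\geq2$ and discrete laws the question has, as far as we know, remained open.

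We answer it in the affirmative for all $d$ and all bounded laws. The limit does not depend on the shape of $\Lambda$, and it is given by a formula in terms of the spectral measures of $\abs{J-z}$. The results are stated in Section~\ref{sec.main} and proved in Sections~\ref{sec.large}--\ref{sec.limit}. Section~\ref{sec.ex} contains two examples which delimit them.

\subsection{Real and complex potentials}
If $b_x$ is real, then $J$ is self-adjoint, and $\rho_\Lambda$ converges to the expectation of the spectral measure of $J$ at the basis vector $\delta_0$; see \cite{PF}. This follows from the ergodic theorem, because $\Tr J_\Lambda^k$ is a sum of local quantities and a compactly supported measure on $\bbR$ is determined by its moments.

A measure on $\bbC$ is not determined by the integrals of $z^k$. The usual substitute, due to Girko \cite{Gi}, is the identity
\begin{equation}
\int_\bbC\log\abs{\lambda-z}\,\dd\rho_\Lambda(\lambda)
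=\frac1{\abs{\Lambda}}\Tr\log\abs{J_\Lambda-z},
\label{a2}
\end{equation}
where $\abs{B}=\sqrt{B^*B}$. Moments do determine the limiting distribution of the singular values of $J_\Lambda-z$. However, a single singular value of size $e^{-c\abs{\Lambda}}$ is invisible in that limit and still changes \eqref{a2} by a constant. For a non-normal matrix this can happen for all $z$ in an open set.

If the law of $b_x$ has a bounded density, the entries of $(J_\Lambda-z)^{-1}$ can be estimated by integrating over one or two values of the potential, as in \cite{AM}. For a Bernoulli potential there is nothing to integrate over, and the randomness of many sites has to be used at once.

\section{Main results}\label{sec.main}

\subsection{Random complex symmetric operators}\label{sec.class}
A matrix is called \emph{symmetric} if it equals its transpose, $A^T=A$. We consider operators
$$
J=A+V,\qquad V=\diag(b_x),
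$$
on $\ell^2(\bbZ^d)$, $d\geq1$. The $b_x$ are bounded, independent, identically distributed and not almost surely constant. The matrix $A$ is symmetric, its norm is bounded by a constant, and $A(x,y)=0$ whenever $\abs{x-y}$ exceeds a constant.

The matrix $A$ may itself be random, independently of $V$. We assume it to be \emph{ergodic}: $A_{\tau_t\omega}(x,y)=A_\omega(x+t,y+t)$ for an ergodic measure preserving action $\tau$ of $\bbZ^d$ on a probability space. Since the shifts of $V$ are mixing, $J$ is ergodic as well. Apart from \eqref{a1}, this class allows complex hopping, periodic and quasi-periodic backgrounds, and bond percolation. (For constant $b_x$, the operator \eqref{a1} is a shift of a self-adjoint one, so nothing is lost by excluding this case.)

\subsection{The spectral data of $J-z$}
Following Pushnitski and \v{S}tampach \cite{PS}, we attach to the symmetric operator $J-z$ a probability measure $\nu_z$ on $[0,\infty)$ and a phase function $\psi_z$ with $\abs{\psi_z}\leq1$. They are defined by
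\begin{align*}
\jap{f(\abs{J-z})\delta_0,\delta_0}&=\int_0^\infty f(s)\,\dd\nu_z(s),
\\
\jap{(J-z)f(\abs{J-z})\delta_0,\delta_0}&=\int_0^\infty sf(s)\psi_z(s)\,\dd\nu_z(s)
\end{align*}
for continuous $f$. The existence of $\psi_z$ is \cite[Theorem~2.2]{PS}, which applies to all bounded complex symmetric operators. We put
$$
U(z):=\bbE\int_0^\infty\log s\,\dd\nu_z(s)\in[-\infty,\infty).
$$

\subsection{The main result}
Finite sets $\Lambda_n\subset\bbZ^d$ form a \emph{F{\o}lner sequence} if the proportion of points of $\Lambda_n$ with a neighbour outside $\Lambda_n$ tends to zero. Growing cubes and balls are examples. We write $\dd^2z$ for the area element.

\begin{theorem}[Density of states]\label{thm.main}
Let $J$ be as in Section~\ref{sec.class}. Then $U$ is the logarithmic potential of a compactly supported probability measure $\rho$, that is, $U(z)=\int\log\abs{\lambda-z}\,\dd\rho(\lambda)$. Moreover:
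\begin{enumerate}[\rm (i)]
\item
Determinants: for every F{\o}lner sequence and every disc $\calD\subset\bbC$,
$$
\lim_{n\to\infty}\bbE\int_\calD\Bigl|\frac1{\abs{\Lambda_n}}\log\abs{\det(J_{\Lambda_n}-z)}-U(z)\Bigr|\,\dd^2z=0.
$$
\item
Eigenvalues: for every F{\o}lner sequence and every $f\in C(\bbC)$,
$$
\int f\,\dd\rho_{\Lambda_n}\to\int f\,\dd\rho\quad\text{in probability.}
$$
\item
Cauchy transform: in the sense of distributions in $z$,
$$
\int_\bbC\frac{\dd\rho(\lambda)}{\lambda-z}
=\lim_{\eta\to0}\bbE\int_0^\infty\frac{s\,\overline{\psi_z(s)}}{s^2+\eta^2}\,\dd\nu_z(s).
$$
\end{enumerate}
\end{theorem}

The measure $\rho=\frac1{2\pi}\Delta U$ is, by definition, the Brown measure \cite{Br} of $J$ with respect to the trace $\bbE\jap{\,\cdot\,\delta_0,\delta_0}$. We prove the theorem in Section~\ref{sec.limit}.

\subsection{Small singular values in finite volume}
Theorem~\ref{thm.main} comes from an estimate which involves no translation invariance. Fix $d\geq1$, $C_0\geq1$, $\kappa>0$ and $0<p\leq1/3$. Let $J=A+\diag(b_x)$ be a matrix indexed by the vertices of a finite graph $X$, and assume the following.
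\begin{itemize}
\item[(H1)]
Every ball of radius $\ell$ in $X$ has at most $C_0(1+\ell)^d$ vertices.
\item[(H2)]
$A$ is non-random and symmetric, $\norm{A}\leq C_0$, and $A(x,y)=0$ unless $x$ and $y$ are equal or adjacent.
\item[(H3)]
The $b_x$ are independent and $\abs{b_x}\leq C_0$. For each $x$ there are two Borel sets at distance at least $\kappa$ from one another, each of which contains $b_x$ with probability at least $p$.
\end{itemize}
For $\eta\geq0$, set
\begin{equation}
\Phi(\eta,z):=\frac1{2\abs{X}}\log\det\bigl(\abs{J-z}^2+\eta^2\bigr).
\label{b1}
\end{equation}
This is an increasing function of $\eta$, and $\Phi(0,z)=\abs{X}^{-1}\log\abs{\det(J-z)}$. From now on, $C$ and $c$ denote positive constants which depend only on $d$, $C_0$, $\kappa$, $p$ and, where it appears, the disc $\calD$. In particular, they do not depend on $X$.

\begin{theorem}[Uniform integrability of the logarithm]\label{thm.finite}
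Assume {\rm (H1)--(H3)}. For every disc $\calD$ and all $0<\eta\leq1/3$,
$$
\bbE\int_\calD\bigl(\Phi(\eta,z)-\Phi(0,z)\bigr)\,\dd^2z
\leq C\exp\Bigl(-c\bigl(\log\log\tfrac1\eta\bigr)^{1/(5d)}\Bigr).
$$
\end{theorem}

This is proved in Section~\ref{sec.det}. We make no claim that the rate is sharp.

\subsection{The self-adjoint block matrix}
Our starting point is the idea by which the inverse spectral problem is solved in \cite{PS}. One replaces the symmetric matrix $B=J-z$ by the self-adjoint matrix
$$
\bB=\begin{pmatrix}0&B\\B^*&0\end{pmatrix}
$$
and keeps track of the structure that $\bB$ inherits from the relation $B^*=\overline B$. If $(\nu,\psi)$ is the spectral data of $B$ at a vertex $x$, then the $2\times2$ block of $(\bB-\ii\eta)^{-1}$ at $x$ equals
$$
\int_0^\infty\begin{pmatrix}\ii\eta&s\psi(s)\\s\overline{\psi(s)}&\ii\eta\end{pmatrix}\frac{\dd\nu(s)}{s^2+\eta^2}.
$$
Its two diagonal entries coincide. They are equal to $\ii m_x$, where
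\begin{equation}
m_x(\eta,z):=\eta\,\jap{(\abs{J-z}^2+\eta^2)^{-1}\delta_x,\delta_x}.
\label{b2}
\end{equation}
The trivial bound is $m_x\leq\eta^{-1}$. We improve on it for most $z$.

\begin{theorem}[Local spectral measures]\label{thm.local}
Assume {\rm (H1)--(H3)}. For every $x\in X$ and all $0<\eta\leq1/3$,
$$
\bbE\area\bigl\{z\in\bbC: m_x(\eta,z)>\eta^{-1/8}\bigr\}
\leq C\exp\Bigl(-c\bigl(\log\log\tfrac1\eta\bigr)^{1/(5d)}\Bigr).
$$
\end{theorem}

The way to Theorem~\ref{thm.finite} has four steps.
\begin{enumerate}[\rm (i)]
\item
Take a ball centred at $x$, with an arbitrary symmetric boundary condition. For very large $\abs{z}$, the Green function at the centre is bounded with high probability (Section~\ref{sec.large}).
\item
This is a system of inequalities between polynomials. At an explicit cost, it remains true for most $z$ of moderate size (Section~\ref{sec.transfer}).
\item
The structure of $\bB$ survives the elimination of the exterior of the ball. As a result, the exterior acts as a family of symmetric boundary conditions, and Theorem~\ref{thm.local} follows (Section~\ref{sec.block}).
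\item
By subharmonicity, a bound on $m_x$ gives a bound on $\Phi(\eta^{3/4},z)-\Phi(\eta,z)$. These bounds are summable over the scales of $\eta$ (Section~\ref{sec.det}).
\end{enumerate}
Symmetry is used in steps (i) and (iii).

\subsection{Related literature}
The closest earlier result is the one-dimensional theorem of \cite{GK}, where the potential of the limit is expressed through the Lyapunov exponent. That paper also allows unbounded entries, which we do not. Further work on tridiagonal matrices concerns strictly ergodic potentials \cite{WWYZ}, slowly varying complex potentials \cite{Sh}, and random perturbations of matrices with slowly varying entries \cite{GS}.

For $d\geq2$, the physics literature reports that without disorder the limiting eigenvalue distribution can depend on the shape of the domain, and predicts that disorder removes this dependence \cite{WSW,XXH}. Theorem~\ref{thm.main} confirms independence of the shape for symmetric operators, at any fixed strength of the disorder.

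The identity \eqref{a2} and the regularisation \eqref{b1} are standard in random matrix theory; see \cite{BC}. \'Sniady \cite{Sn} proved that adding a small full Gaussian matrix forces convergence to the Brown measure. Discrete entries are treated in \cite{TV} and, for sparse matrices, in \cite{SSS}. Those proofs use randomness in all entries, whereas we have it only on the diagonal.

For the self-adjoint Anderson--Bernoulli model, the Wegner estimates of \cite{BK,DS,LZ} combine unique continuation with the monotonicity of eigenvalues in the potential. Singular values of $J-z$ have no such monotonicity, and (H2) does not imply unique continuation.

Several of our tools have precedents. Degeneracies are removed by successive layers of a discrete potential in Imbrie's work \cite{Im}. Algebraic arguments that yield a conclusion at generic energies are familiar from the theory of operators on a strip; compare \cite{GM}. Lemma~\ref{lma.transfer} is an elementary relative of the effective {\L}ojasiewicz inequalities \cite{JKS}. The reduction to finitely many values in Section~\ref{sec.block} is a variant of the Bernoulli decomposition \cite{AGKW}, and the averaging of a M\"obius function there is in the spirit of \cite{AM}.

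\section{The Green function at large $z$}\label{sec.large}

\subsection{The local problem}\label{sec.setup}
Let $\ell\geq1$ be an integer, and put
\begin{equation}
N:=\lceil C_0(1+\ell)^d\rceil,\qquad \theta_\ell:=N(1-p^2)^\ell.
\label{c0}
\end{equation}
Let $Q$ be a graph with at most $N$ vertices, all of them within distance $\ell$ of a vertex $o$. Denote by $S_j$ the set of vertices at distance $j$ from $o$. Let $A$ be a matrix on $Q$ satisfying (H2) with $C_0+1$ in place of $C_0$. Let $V=\diag(b_x)$ satisfy (H3), and suppose in addition that each $b_x$ takes at most three values.

A \emph{boundary matrix} is a complex symmetric matrix $\Sigma$ on $Q$ which vanishes outside $S_\ell\times S_\ell$. There is no restriction on its norm. In this section and the next we write
$$
B=A+V-z+\Sigma,\qquad P_V=\det B,\qquad P'_V=\det B_{Q\setminus\{o\}}.
$$
Thus $B^{-1}(o,o)=P'_V/P_V$ when $B$ is invertible. We wish to estimate
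$$
q(z,L):=\sup_\Sigma\bbP\bigl(\abs{P'_V}>L\abs{P_V}\bigr),
$$
where the supremum is over all non-random boundary matrices.

\begin{proposition}\label{prp.large}
If $\abs{z}\geq C4^N$, then $q(z,1)\leq\theta_\ell$.
\end{proposition}

\subsection{The effect of one layer}
For a $k\times k$ matrix $Y$, let $\calN(Y,\tau)$ be the number of its singular values in $[0,\tau]$. Equivalently, this is the largest dimension of a subspace on which $\norm{Yu}\leq\tau\norm{u}$. For $k\times k$ matrices we have
\begin{gather}
\calN(Y,\tau)\leq\calN(Y+Y',\tau+\norm{Y'}),\qquad
\calN(Y,\tau)\leq\calN(KYK',\norm{K}\norm{K'}\tau),
\label{c1}
\\
\calN(Y,\tau)+\calN(Y',\tau)\leq k+\calN(Y-Y',2\tau).
\label{c2}
\end{gather}
The first two inequalities are standard, and the third follows by intersecting two subspaces.

\begin{lemma}\label{lma.layer}
Let $Y$ be a non-random symmetric matrix of size at most $N$, and let $V$ be a diagonal matrix of the same size satisfying {\rm (H3)}. If $T\geq C2^N$, then
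$$
\bbE\,\calN(Y+V,1/T)\leq(1-p^2)\,\calN(Y,T).
$$
\end{lemma}

\begin{proof}
Put $k=\calN(Y,T)$. If $k=0$, both sides vanish, so let $k\geq1$.

\emph{Step 1: reduction to size $k$.}
By the Takagi factorisation \cite[Section~4.4]{HJ}, there is a unitary matrix $\Omega$ such that $\Omega^TY\Omega$ is diagonal, with the singular values of $Y$ on the diagonal. Write $\Omega=(E\ \ F)$, where the $k$ columns of $E$ correspond to the singular values in $[0,T]$. Split $W=\Omega^T(Y+V)\Omega$ into blocks accordingly. Then
$$
\norm{W_{12}},\ \norm{W_{21}}\leq C_0,\qquad\norm{W_{22}^{-1}}\leq2/T.
$$
Multiplication on the left and on the right by block triangular matrices of norm at most $2$ turns $W$ into the direct sum of $W_{11}-W_{12}W_{22}^{-1}W_{21}$ and $W_{22}$. The second summand has no singular values below $T/2$. Hence \eqref{c1} gives
$$
\calN(Y+V,1/T)\leq\calN(W_{11},C/T),\qquad W_{11}=E^TYE+E^TVE.
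$$

\emph{Step 2: choice of coordinates.}
The columns of $E$ are orthonormal. By the Cauchy--Binet formula, there is a set $I$ of $k$ rows such that the corresponding square submatrix $E_I$ satisfies $\abs{\det E_I}^2\geq2^{-N}$. Since $\norm{E_I}\leq1$, it follows that $\norm{E_I^{-1}}^2\leq2^N$. Now
$$
(E_I^T)^{-1}W_{11}E_I^{-1}=Y'+V_I,\qquad V_I=\diag(b_x)_{x\in I},
$$
where $Y'$ depends only on the $b_x$ with $x\notin I$. Therefore
$$
\calN(Y+V,1/T)\leq\calN(Y'+V_I,\tau),\qquad\tau=C2^N/T.
$$
If the constant in the hypothesis on $T$ is large enough, then $2\tau<\kappa$.

\emph{Step 3: two copies.}
Condition on $Y'$, and let $\widetilde V_I$ be an independent copy of $V_I$. Each diagonal entry of $V_I-\widetilde V_I$ has modulus at least $\kappa$ with probability at least $2p^2$. By \eqref{c2},
$$
2\,\bbE\,\calN(Y'+V_I,\tau)\leq k+\bbE\,\calN(V_I-\widetilde V_I,2\tau)\leq k+(1-2p^2)k,
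$$
which is the required bound.
\end{proof}

\subsection{Proof of Proposition~\ref{prp.large}}
Put $T=\abs{z}^{1/2}$. If $S_\ell$ is empty, then $\Sigma=0$ and $\norm{B^{-1}}\leq1$, so there is nothing to prove. Otherwise all the sets $S_0,\dots,S_\ell$ are non-empty.

For $\Sigma=0$, all principal submatrices of $B$ are invertible, for each of the finitely many values of $V$. Hence the same is true for a dense set of boundary matrices. The inequality $\abs{P'_V}>\abs{P_V}$ is stable under small changes of $\Sigma$, so it suffices to consider $\Sigma$ from this dense set.

Let $G_j$ be the submatrix of $B^{-1}$ on $S_j$. Removing $S_j$ splits $Q$ into an inner part $I_j=S_0\cup\dots\cup S_{j-1}$ and an outer part $O_j$, and $B$ has no non-zero entries between these parts. The Schur complement formula gives
\begin{equation}
G_j^{-1}=Y_j+V_{S_j}-B_{S_j,I_j}B_{I_j}^{-1}B_{I_j,S_j},
\label{c3}
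\end{equation}
where
$$
Y_j=(A-z+\Sigma)_{S_j}-B_{S_j,O_j}B_{O_j}^{-1}B_{O_j,S_j}.
$$
Here $B_{I}^{-1}$ is the inverse of the submatrix $B_I$, and terms with an empty index set are absent. The matrix $Y_j$ is symmetric and depends only on the potential in $O_j$.

Since $I_j$ does not meet $S_\ell$, we have $\norm{B_{I_j}^{-1}}\leq2T^{-2}$. So the last term in \eqref{c3} has norm at most $CT^{-2}$. For $j\geq1$ we also have
$$
(B^{-1})_{I_j}=B_{I_j}^{-1}+B_{I_j}^{-1}B_{I_j,S_j}\,G_j\,B_{S_j,I_j}B_{I_j}^{-1}.
$$
Consequently the singular values, listed in decreasing order and continued by zeros, satisfy
\begin{equation}
s_i(G_{j-1})\leq2T^{-2}+CT^{-4}s_i(G_j).
\label{c4}
\end{equation}

Let $k_j=\calN(Y_j,T)$. By \eqref{c3}, the matrix $G_{j-1}$ has at least $k_{j-1}$ singular values which are $\geq1/(2T)$. By \eqref{c4}, the matrix $G_j$ has at least $k_{j-1}$ singular values which are $\geq cT^3$. Using \eqref{c3} once more, we get
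$$
k_{j-1}\leq\calN(Y_j+V_{S_j},CT^{-2})\leq\calN(Y_j+V_{S_j},1/T).
$$
Condition on the potential in $O_j$ and apply Lemma~\ref{lma.layer}. This gives $\bbE k_{j-1}\leq(1-p^2)\bbE k_j$. As $k_\ell\leq N$, we conclude that $\bbP(k_0\neq0)\leq\theta_\ell$. Finally, if $k_0=0$, then $\abs{Y_0}>T$ and $\abs{B^{-1}(o,o)}=\abs{Y_0+b_o}^{-1}\leq1$. \qed

\section{From large $z$ to typical $z$}\label{sec.transfer}

The worst boundary matrix may depend on $z$ in an arbitrary way, so Proposition~\ref{prp.large} cannot be continued analytically as it stands. We first eliminate $\Sigma$, by replacing the inequality with a polynomial identity. Such identities form the kernel of a matrix that depends polynomially on $z$.

\subsection{Three classical facts}
We use the following results.
\begin{enumerate}[\rm (a)]
\item
Perron's theorem: algebraically dependent polynomials of degree at most $D$ in $t$ variables satisfy a non-trivial polynomial relation of degree at most $D^t$. See \cite{BMS} for this form of the statement.
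\item
The Euclidean closure of the image of a polynomial map $\bbC^t\to\bbC^k$ is an irreducible algebraic variety \cite[Chapter~2]{Mu}.
\item
P\'olya's inequality: for a monic polynomial $P$ of degree $k$ in one variable, the set $\{\abs{P}<\eps^k\}$ has area at most $\pi\eps^2$; see \cite[Chapter~5]{Ra}.
\end{enumerate}

\subsection{From an inequality to an identity}
Let $D,M,t$ be positive integers and $n_0=(D+1)^{t+1}$. Let $\calR$ be the space of homogeneous polynomials of degree $n_0$ in $y_0,\dots,y_M$, with the $\ell^2$ norm of the coefficients. We call $R\in\calR$ \emph{monic} if its coefficient of $y_0^{n_0}$ equals $1$. For a vector, $\abs{\cdot}$ is the Euclidean norm.

\begin{lemma}\label{lma.monic}
Let $g$ and the components of $f=(f_1,\dots,f_M)$ be polynomials of degree at most $D$ on $\bbC^t$, and suppose that $\abs{g}\leq\abs{f}$ everywhere. Then there is a monic $R\in\calR$ such that $R(g,f)=0$ identically and
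$$
\norm{R}\leq L_0:=\bigl(1+\sqrt M(6n_0)^M\bigr)^{n_0}.
$$
\end{lemma}

\begin{proof}
If $f=0$, take $R=y_0^{n_0}$. Assume that $f\neq0$.

Call a tuple $h=(h_1,\dots,h_k)$ of polynomials of degree at most $D$ \emph{dependent} if $P(h)=0$ for some non-zero homogeneous $P$. This means that $\lambda h_1,\dots,\lambda h_k$ are algebraically dependent, where $\lambda$ is an additional variable. By (a), we may then take $\deg P\leq n_0$.

\emph{Step 1: removing one coordinate.}
Let $h$ be dependent. Normalise $P$ so that the maximum of $\abs{P}$ on the unit sphere is $1$. After a unitary change of coordinates, the maximum is attained at $e_1=(1,0,\dots,0)$. Cauchy's estimate with radius $1/n_0$ shows that $\abs{\nabla P}\leq3n_0$ in the unit ball.

Let $y=(y_1,y')$ be a zero of $P$ on the unit sphere. Multiplying by a unimodular number, we may assume $y_1\geq0$, and then $\abs{y-e_1}\leq2\abs{y'}$. Therefore $1\leq6n_0\abs{y'}$. By homogeneity, $\abs{h}\leq6n_0\abs{h'}$ on $\bbC^t$, where $h'=(h_2,\dots,h_k)$ in the new coordinates.

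Start from $f$ and repeat this step for as long as possible. We arrive at a tuple $h=\Pi f$ of some length $k\geq1$ which is not dependent. The matrix $\Pi$ has orthonormal rows, and
$$
\abs{g}\leq\abs{f}\leq K\abs{h},\qquad K=(6n_0)^M.
$$

\emph{Step 2: the relation for $g$.}
Let $Z\subset\bbC^{1+k}$ be the closure of the set of points $\lambda(g(w),h(w))$ with $\lambda\in\bbC$, $w\in\bbC^t$. By (b), it is an irreducible algebraic cone. Its dimension is at least $k$, because $h$ is not dependent. It is contained in $\{(y_0,y):\abs{y_0}\leq K\abs{y}\}$, so it is not the whole space. Hence $Z$ is the zero set of an irreducible homogeneous polynomial $P$. This polynomial divides every homogeneous relation for $(g,h)$, and so $\deg P\leq n_0$.

Since $(1,0)\notin Z$, we can normalise $P$ by $P(1,0)=1$. For each $y$, all roots of $P(\cdot,y)$ have modulus at most $K\abs{y}$. Thus
$$
\abs{P(y_0,y)}\leq(\abs{y_0}+K\abs{y})^{\deg P}.
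$$
The polynomial $R(y_0,y)=y_0^{n_0-\deg P}P(y_0,\Pi y)$ is monic and satisfies $R(g,f)=0$. It is bounded by $L_0$ on the unit torus, so $\norm{R}\leq L_0$ by Parseval's identity.
\end{proof}

\subsection{Moving the parameter}

\begin{lemma}\label{lma.transfer}
Let $g$ and the components of $f=(f_1,\dots,f_M)$ be polynomials of degree at most $D$ in $(z,w)\in\bbC\times\bbC^t$. Let $r\geq1$ and $0<\eps<1$. Suppose that $\abs{g}\leq\abs{f}$ for $\abs{z}=r$ and all $w$. Then, for all $z$ in the disc $\abs{z}\leq r$ outside a set of area at most $\pi\eps^2$,
$$
\abs{g(z,w)}\leq L_1\abs{f(z,w)}\quad\text{for all }w\in\bbC^t,
$$
where
$$
\log L_1\leq C(D+1)^{(t+2)^2}\bigl(M+\log(r/\eps)\bigr).
$$
\end{lemma}

\begin{proof}
Consider the linear map which sends $R\in\calR$ to the list of coefficients of the polynomial $w\mapsto R(g(z,w),f(z,w))$. Its matrix has at most $(n_0D+1)^t$ rows, and its entries are polynomials in $z$ of degree at most $n_0D$. Let $k$ be the maximum of its rank over $z\in\bbC$. Choose rows $l_1(z),\dots,l_k(z)$ which are linearly independent for some $z$. Let $e$ be the functional on $\calR$ that gives the coefficient of $y_0^{n_0}$, and set
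$$
\alpha(z)=l_1(z)\wedge\dots\wedge l_k(z),\qquad\beta(z)=e\wedge\alpha(z).
$$
These are vector-valued polynomials of degree at most $n_1:=(D+1)^{(t+1)(t+2)}$.

We discard the finitely many zeros of $\alpha$. At any other $z$, the chosen rows span the row space. The ratio $\norm{\beta(z)}/\norm{\alpha(z)}$ is the distance from $e$ to that space, which is the norm of the restriction of $e$ to the kernel. In other words,
\begin{equation}
\frac{\norm{\alpha(z)}}{\norm{\beta(z)}}
=\inf\bigl\{\norm{R}: R\text{ is monic and }R(g(z,\cdot),f(z,\cdot))=0\bigr\}.
\label{d1}
\end{equation}
By Lemma~\ref{lma.monic}, we have $\norm{\alpha}\leq L_0\norm{\beta}$ on the circle $\abs{z}=r$. Let $z_*$ be a point of this circle at which $\norm{\beta}$ is largest. By the maximum principle,
\begin{equation}
\norm{\alpha(z)}\leq L_0\norm{\beta(z_*)},\qquad\abs{z}\leq r.
\label{d2}
\end{equation}

Let $\lambda_i$ be the roots of the scalar polynomial $\jap{\beta(z),\beta(z_*)}$. Then
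$$
\frac{\norm{\beta(z)}}{\norm{\beta(z_*)}}\geq\prod_i\frac{\abs{z-\lambda_i}}{\abs{z_*-\lambda_i}}.
$$
Let $\abs{z}\leq r$. Each factor with $\abs{\lambda_i}\geq2r$ is at least $1/3$. In the remaining factors the denominators are at most $3r$, and we apply (c) to the product of the numerators. So the right hand side is at least $(\eps/3r)^{n_1}$ outside a set of area at most $\pi\eps^2$.

For such $z$, \eqref{d1} and \eqref{d2} provide a monic relation $R(g,f)=0$ with $\norm{R}\leq L_0(3r/\eps)^{n_1}$. It has at most $(M+1)^{n_0}$ terms. At a point $w$ where $\abs{g}>\abs{f}$, it gives
$$
\abs{g}^{n_0}\leq(M+1)^{n_0}\norm{R}\,\abs{g}^{n_0-1}\abs{f}.
$$
Thus we can take $L_1=(M+1)^{n_0}L_0(3r/\eps)^{n_1}$. The bound on $\log L_1$ follows, since $\log L_0\leq CMn_0^2$ and $n_0^2\leq n_1$.
\end{proof}

\subsection{The local problem at typical $z$}

\begin{proposition}\label{prp.typical}
In the setting of Section~\ref{sec.setup}, let $L=\exp(\exp(CN^5))$ with $C$ sufficiently large. Then
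$$
\int_{\abs{z}\leq2C_0+1}q(z,L)\,\dd^2z\leq C\theta_\ell.
$$
\end{proposition}

\begin{proof}
The matrix $V$ takes at most $3^N$ values. Let $\calA$ be any set of these values with $\bbP(V\in\calA)>\theta_\ell$. Parametrise the boundary matrices linearly by $w\in\bbC^t$ with $t=N^2$, leaving some variables unused, and put
$$
g=\prod_{V\in\calA}P'_V,\qquad
f_V=P_V\prod_{W\in\calA\setminus\{V\}}P'_W,\quad V\in\calA.
$$
These are polynomials in $(z,w)$ of degree at most $D=N3^N$. Let $r=C4^N\geq2C_0+1$ be as in Proposition~\ref{prp.large}. For $\abs{z}=r$ and any $w$, that proposition shows that $\abs{P'_V}\leq\abs{P_V}$ for at least one $V\in\calA$. Hence $\abs{g}\leq\abs{f}$.

Apply Lemma~\ref{lma.transfer} with $M=\abs{\calA}\leq3^N$ and $\eps=2^{-3^N}$. For these parameters $\sqrt M\,L_1\leq L$. So, outside a set of $z$ of area at most $\pi\eps^2$, we have $\abs{g}\leq L\max_V\abs{f_V}$ for all $w$. For such $z$ there is no boundary matrix for which $\abs{P'_V}>L\abs{P_V}$ holds for all $V\in\calA$ simultaneously.

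There are at most $2^{3^N}$ sets $\calA$. The union of their exceptional sets has area at most $\pi2^{-3^N}\leq\pi\theta_\ell$, and outside this union $q(z,L)\leq\theta_\ell$.
\end{proof}

\section{The block matrix: proof of Theorem~\ref{thm.local}}\label{sec.block}

\subsection{The set-up}
We return to the graph $X$ and write $B=J-z$. Fix a vertex $o$ and an integer $\ell\geq1$, and let $N$ and $\theta_\ell$ be given by \eqref{c0}. Let $Q$ be the ball of radius $\ell$ about $o$, let $S_\ell$ be the set of vertices at distance $\ell$ from $o$, and let $O=X\setminus Q$. We abbreviate $m=m_o(\eta,z)$.

\subsection{Step (i): elimination of the exterior}
Let $\bB_O$ be the block matrix built from $B_O$. Since $B_O^*=\overline{B_O}$, we have
$$
(\bB_O-\ii\eta)^{-1}=\begin{pmatrix}\ii K&Z\\\overline Z&\ii\overline K\end{pmatrix},
$$
where
$$
K=\eta(B_OB_O^*+\eta^2)^{-1}\geq0,\qquad Z=B_O(B_O^*B_O+\eta^2)^{-1}=Z^T.
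$$
Put $F=B_{Q,O}$. The blocks of $\bB$ which connect $Q$ and $O$ are
$$
\bB_{Q,O}=\begin{pmatrix}0&F\\\overline F&0\end{pmatrix},\qquad
\bB_{O,Q}=\begin{pmatrix}0&F^T\\F^*&0\end{pmatrix}.
$$
Multiplying out, we find that the Schur complement of $\bB-\ii\eta$ on $Q$ is
\begin{equation}
\begin{pmatrix}-\ii\Gamma&Y\\Y^*&-\ii\overline\Gamma\end{pmatrix},
\qquad Y=B_Q+\Sigma_0,\quad\Gamma=\eta+\Gamma_0,
\label{e1}
\end{equation}
with
$$
\Sigma_0=-F\overline ZF^T,\qquad\Gamma_0=F\overline KF^*\geq0.
$$
The matrix $\Sigma_0$ is symmetric. Both $\Sigma_0$ and $\Gamma_0$ vanish outside $S_\ell\times S_\ell$, and neither depends on the potential in $Q$. (If $O$ is empty, both are zero.)

The lower right block of the inverse of \eqref{e1} is $\ii(\overline\Gamma+Y^*\Gamma^{-1}Y)^{-1}$. Therefore
\begin{equation}
m=\jap{(\overline\Gamma+Y^*\Gamma^{-1}Y)^{-1}\delta_o,\delta_o}
=\sup_{u\neq0}\frac{\abs{u(o)}^2}{\jap{\overline\Gamma u,u}+\norm{\Gamma^{-1/2}Yu}^2}.
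\label{e2}
\end{equation}

\subsection{Step (ii): a family of symmetric matrices}
Let $R=(\sqrt\eta\,I\ \ \Gamma_0^{1/2})$. This is a matrix of size $\abs{Q}\times2\abs{Q}$ with $RR^*=\Gamma$, so that $\norm{R^Tu}^2=\jap{\overline\Gamma u,u}$. Let $\Xi=\diag(\xi_i)$ be an auxiliary matrix of size $2\abs{Q}$, whose diagonal entries are independent and uniformly distributed in the unit disc. Put
$$
Y_\Xi=Y+R\,\Xi R^T,\qquad\gamma=Y_\Xi^{-1}(o,o).
$$
The matrix $Y_\Xi$ is symmetric. It is almost surely invertible, since $\eta>0$ makes its determinant a non-zero polynomial in the $\xi_i$.

\begin{lemma}\label{lma.disc}
Fix $J$ and $z$, and let $L>0$. If $m\geq8N^{3/2}L$, then $\abs{\gamma}>L$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $v=Y_\Xi^{-1}\delta_o$. By symmetry, for any vector $u$ we have
$$
u(o)=v^TY_\Xi u=v^TYu+(R^Tv)^T\,\Xi\,R^Tu.
$$
Since $\norm{\Gamma^{1/2}\overline v}=\norm{R^Tv}$, it follows that
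$$
\abs{u(o)}\leq\norm{R^Tv}\bigl(\norm{\Gamma^{-1/2}Yu}+\norm{R^Tu}\bigr).
$$
By \eqref{e2}, this gives $m\leq2\norm{R^Tv}^2$. Using symmetry again, we compute
$$
\frac{\partial\gamma}{\partial\xi_i}=-\bigl((R^Tv)_i\bigr)^2.
$$
So for almost every $\Xi$ there is an index $i$ with $\abs{\partial\gamma/\partial\xi_i}\geq m/(4N)$.

Fix $i$ and all the variables except $\xi_i$. As $\xi_i$ enters $Y_\Xi$ through a matrix of rank at most one, $\gamma$ is either a constant or a M\"obius function of $\xi_i$. In the second case it is injective. By the change of variables formula, the set of $\xi_i$ on which $\abs{\gamma}\leq L$ and $\abs{\partial\gamma/\partial\xi_i}\geq m/(4N)$ has area at most $\pi L^2(4N/m)^2$. Summing over $i$, we obtain
$$
\bbP(\abs{\gamma}\leq L)\leq32N^3L^2/m^2\leq1/2.\qedhere
$$
\end{proof}

\subsection{Step (iii): reduction to the local problem}
By (H3), the law of $b_x$ can be written as $p\mu_1+p\mu_2+(1-2p)\mu_3$. Here $\mu_1$ and $\mu_2$ are its normalised restrictions to the two sets in (H3), and $\mu_3$ is a probability measure. So $b_x$ can be generated in two stages. First we draw three numbers with the laws $\mu_1,\mu_2,\mu_3$. Then we select one of them, with the probabilities $p,p,1-2p$.

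Split $\Xi=\Xi_1\oplus\Xi_2$ into two blocks of size $\abs{Q}$. Then
$$
Y_\Xi=(A_Q+\eta\,\Xi_1)+V_Q-z+\Sigma,\qquad
\Sigma=\Sigma_0+\Gamma_0^{1/2}\,\Xi_2\,(\Gamma_0^{1/2})^T.
$$
Condition on $\Xi$, on the potential in $O$, and on the first stage at the vertices of $Q$. We are now in the setting of Section~\ref{sec.setup}, with $A_Q+\eta\,\Xi_1$ in place of $A$. This matrix and the conditional law of $V_Q$ do not depend on $z$. The boundary matrix $\Sigma$ does, but the supremum in the definition of $q$ allows for this. Thus the conditional probability of $\abs{\gamma}>L$ is at most $q(z,L)$ for almost every $z$.

Take $L$ from Proposition~\ref{prp.typical}. That proposition, Lemma~\ref{lma.disc} and Fubini's theorem give
\begin{equation}
\bbE\area\bigl\{\abs{z}\leq2C_0+1: m\geq8N^{3/2}L\bigr\}
\leq2\int_{\abs{z}\leq2C_0+1}\bbP(\abs{\gamma}>L)\,\dd^2z\leq C\theta_\ell.
\label{e3}
\end{equation}

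\subsection{Step (iv): the choice of $\ell$}
For $\abs{z}>2C_0+1$ we have $\norm{B^{-1}}\leq1$, hence $m\leq\eta$, and such $z$ do not contribute. In particular, the theorem is trivial for $\eta$ bounded away from zero. For small $\eta$, let $\ell$ be the largest integer such that $8N^{3/2}L\leq\eta^{-1/8}$. Since $\log\log L\leq C\ell^{5d}$, we have
$$
\ell\geq c\bigl(\log\log\tfrac1\eta\bigr)^{1/(5d)}.
$$
As $\theta_\ell\leq Ce^{-c\ell}$, Theorem~\ref{thm.local} follows from \eqref{e3}. \qed

\section{Determinants: proof of Theorem~\ref{thm.finite}}\label{sec.det}

\subsection{A deterministic lemma}
The next statement requires neither randomness nor symmetry.

\begin{lemma}\label{lma.det}
Let $J$ be an $n\times n$ matrix with $\norm{J}\leq2C_0$, and define $\Phi$ and $m_x$ by \eqref{b1} and \eqref{b2}. Let $0<\eta<1$, and let $a_x$ be the area of the set $\{z:m_x(\eta,z)>\eta^{-1/8}\}$. If $\sum_xa_x\leq\theta n$ with $\theta>0$, then
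$$
\int_\calD\bigl(\Phi(\eta^{3/4},z)-\Phi(\eta,z)\bigr)\,\dd^2z\leq C\bigl(\sqrt\theta+\eta^{1/4}\bigr).
$$
\end{lemma}

\begin{proof}
Put $B=J-z$ and $H=H(z)=B^*B+\eta^2$. Split the indices into
$$
G=\{x:a_x\leq\sqrt\theta\},\qquad E=\{x:a_x>\sqrt\theta\}.
$$
These sets do not depend on $z$, and $\abs{E}\leq\sqrt\theta\,n$. Let $\Pi_G$ and $\Pi_E$ be the coordinate projections. We add $\eta^{3/2}$ to the diagonal of $H$, first on $G$ and then on $E$.

\emph{Step 1: the indices in $G$.}
Denote by $[f](z)$ the mean value of $f$ over the disc of area $7\sqrt\theta$ centred at $z$. We have $H^{-1}(x,x)\leq\eta^{-2}$ everywhere, and $H^{-1}(x,x)\leq\eta^{-9/8}$ outside a set of area $a_x$. Hence, for $x\in G$,
\begin{equation}
[\log H^{-1}(x,x)]\leq\bigl(\tfrac67\cdot\tfrac98+\tfrac17\cdot2\bigr)\log\tfrac1\eta=\tfrac54\log\tfrac1\eta.
\label{f1}
\end{equation}

Let $I\subset G$, and let $I^c$ be its complement in the set of all indices. By the Cauchy--Binet formula, the principal minor $\det H_{I^c}$ is a sum of squared moduli of polynomials in $z$. So its logarithm is subharmonic. On the other hand, Jacobi's identity and Hadamard's inequality give
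$$
\det H_{I^c}=\det H\cdot\det\bigl((H^{-1})_I\bigr)\leq\det H\prod_{x\in I}H^{-1}(x,x).
$$
The mean value inequality and \eqref{f1} now imply that, at \emph{every} point $z$,
$$
\det H_{I^c}\leq\eta^{-5\abs{I}/4}\exp[\log\det H].
$$
Put $H_1=H+\eta^{3/2}\Pi_G$. Expanding the determinant, we obtain
$$
\det H_1=\sum_{I\subset G}\eta^{3\abs{I}/2}\det H_{I^c}\leq(1+\eta^{1/4})^n\exp[\log\det H].
$$
In other words,
\begin{equation}
\frac1{2n}\log\det H_1\leq[\Phi(\eta,\cdot)]+\tfrac12\eta^{1/4}.
\label{f2}
\end{equation}

\emph{Step 2: the cost of averaging.}
The function $\Phi(\eta,\cdot)$ is subharmonic and grows like $\log\abs{z}$, so its Riesz measure has mass one. For $f(z)=\log\abs{z-\lambda}$, the difference $[f]-f$ is non-negative, and a direct computation shows that its integral over $\bbC$ is a quarter of the area of the averaging disc. Therefore
\begin{equation}
\int_\calD\bigl([\Phi(\eta,\cdot)]-\Phi(\eta,\cdot)\bigr)\,\dd^2z\leq\tfrac74\sqrt\theta.
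\label{f3}
\end{equation}

\emph{Step 3: the indices in $E$.}
For a vector $u$ with components $u_E$ and $u_G$, we have $B_Eu_E=\Pi_EBu-\Pi_EJu_G$. Hence
$$
\eta^{3/2}\norm{B_Eu_E}^2\leq C\eta^{3/2}\bigl(\norm{Bu}^2+\norm{u_G}^2\bigr)\leq C\jap{H_1u,u}.
$$
Minimising over $u_G$, we see that the Schur complement of $H_1$ on $E$ is bounded below by $C^{-1}\eta^{3/2}B_E^*B_E$. Since $H+\eta^{3/2}=H_1+\eta^{3/2}\Pi_E$, it follows that for $z\in\calD$,
$$
\frac{\det(H+\eta^{3/2})}{\det H_1}\leq\det\bigl(I+C(B_E^*B_E)^{-1}\bigr)\leq\frac{C^{\abs{E}}}{\abs{\det(J_E-z)}^2}.
$$
Up to a sign, $\det(J_E-z)$ is a product of $\abs{E}$ factors $z-\lambda$. The integral of $-\log\abs{z-\lambda}$ over $\calD$ is bounded above uniformly in $\lambda$. Thus
\begin{equation}
\frac1{2n}\int_\calD\log\frac{\det(H+\eta^{3/2})}{\det H_1}\,\dd^2z\leq\frac{C\abs{E}}n\leq C\sqrt\theta.
\label{f4}
\end{equation}

It remains to note that $2n\,\Phi(\eta^{3/4},z)\leq\log\det(H+\eta^{3/2})$ and to combine \eqref{f2}, \eqref{f3} and \eqref{f4}.
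\end{proof}

\subsection{Summation over the scales}
Let $\eta_j=\eta^{(4/3)^j}$ for $j\geq0$. Then $\eta_{j-1}=\eta_j^{3/4}$, and
$$
t_j:=\log\log\tfrac1{\eta_j}=t_0+j\log\tfrac43.
$$
Apply Lemma~\ref{lma.det} at the scale $\eta_j$ and take expectations. By Theorem~\ref{thm.local} and the concavity of the square root,
$$
\bbE\int_\calD\bigl(\Phi(\eta_{j-1},z)-\Phi(\eta_j,z)\bigr)\,\dd^2z\leq C\exp\bigl(-c\,t_j^{1/(5d)}\bigr);
$$
the term $\eta_j^{1/4}$ has been absorbed into the right hand side. Now sum over $j\geq1$. By monotone convergence, the sum on the left is the quantity in Theorem~\ref{thm.finite}. The sum on the right is at most $C\exp(-c\,t_0^{1/(5d)})$, with new constants. This proves Theorem~\ref{thm.finite}. \qed

\section{The infinite volume limit: proof of Theorem~\ref{thm.main}}\label{sec.limit}

\subsection{The regularised determinant}
Let $\Lambda_n$ be a F{\o}lner sequence, and let $P$ be a polynomial in two non-commuting variables. The diagonal entries of $P(J_{\Lambda_n},J_{\Lambda_n}^*)$ and $P(J,J^*)$ are uniformly bounded. They agree at all points of $\Lambda_n$ except those within a fixed distance of the complement, and there are $o(\abs{\Lambda_n})$ such points. By the mean ergodic theorem,
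\begin{equation}
\frac1{\abs{\Lambda_n}}\Tr P(J_{\Lambda_n},J_{\Lambda_n}^*)\to\bbE\jap{P(J,J^*)\delta_0,\delta_0}\quad\text{in }L^1(\bbP).
\label{g1}
\end{equation}
Let $\Phi_n$ be the function \eqref{b1} for $J_{\Lambda_n}$. For $\eta>0$, put
$$
U_\eta(z)=\tfrac12\,\bbE\int_0^\infty\log(s^2+\eta^2)\,\dd\nu_z(s).
$$
Approximating $\log(s^2+\eta^2)$ by polynomials in $s^2$, we deduce from \eqref{g1} that $\Phi_n(\eta,z)\to U_\eta(z)$ in $L^1(\bbP)$ for every $z$. By dominated convergence,
\begin{equation}
\bbE\int_\calD\abs{\Phi_n(\eta,z)-U_\eta(z)}\,\dd^2z\to0.
\label{g2}
\end{equation}

The function $U_\eta$ is continuous. It is a locally bounded limit of the subharmonic functions $\bbE\Phi_n(\eta,\cdot)$, so it is subharmonic. As $\eta\to0$, it decreases to $U$, which is finite for large $\abs{z}$. Hence $U$ is subharmonic, and $U_\eta\to U$ in $L^1_{\rm loc}$.

\subsection{Proof of parts (i) and (ii)}
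Make $\Lambda_n$ into a graph by joining the points whose distance does not exceed the range of $A$. Conditionally on $A$, hypotheses (H1)--(H3) hold with constants independent of $n$ and $A$. For (H3), take small discs about two distinct points in the support of the law of $b_x$. Now write
$$
\abs{\Phi_n(0,\cdot)-U}\leq\bigl(\Phi_n(\eta,\cdot)-\Phi_n(0,\cdot)\bigr)+\abs{\Phi_n(\eta,\cdot)-U_\eta}+(U_\eta-U).
$$
Integrate over $\calD$, take expectations, and let first $n\to\infty$ and then $\eta\to0$. By Theorem~\ref{thm.finite} and \eqref{g2}, we obtain (i).

Put $\rho=\frac1{2\pi}\Delta U$. Since $\rho_{\Lambda_n}=\frac1{2\pi}\Delta\Phi_n(0,\cdot)$, part (i) gives (ii) for smooth compactly supported $f$. All the measures $\rho_{\Lambda_n}$ are probability measures supported in one closed disc. So the same is true of $\rho$, and (ii) extends to continuous $f$. It also follows that the logarithmic potentials of $\rho_{\Lambda_n}$ converge to that of $\rho$ as distributions. Thus the potential of $\rho$ equals $U$ almost everywhere, and then everywhere, as both functions are subharmonic.

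\subsection{Proof of part (iii)}
With $B=J_{\Lambda_n}-z$, we have
$$
-2\,\partial_z\Phi_n(\eta,z)=\frac1{\abs{\Lambda_n}}\,\overline{\Tr B(B^*B+\eta^2)^{-1}}.
$$
We pass to the limit by \eqref{g1} and \eqref{g2}, and use the definition of $\psi_z$. This gives
$$
-2\,\partial_zU_\eta(z)=\bbE\int_0^\infty\frac{s\,\overline{\psi_z(s)}}{s^2+\eta^2}\,\dd\nu_z(s).
$$
As $\eta\to0$, the left hand side converges as a distribution to $-2\,\partial_zU=\int(\lambda-z)^{-1}\dd\rho(\lambda)$. This completes the proof of Theorem~\ref{thm.main}. \qed

\begin{remark*}
For the operator \eqref{a1}, cubes with periodic boundary conditions give the same limit $\rho$. Indeed, discrete tori satisfy (H1), and \eqref{g1} does not depend on the entries near the boundary.
\end{remark*}

\section{Examples: the roles of symmetry and randomness}\label{sec.ex}

Let $S$ be the nilpotent Jordan block of size $n$. It has $n-1$ singular values equal to~$1$.

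\subsection{Without symmetry}
Take $A=S$ and $b_x=\pm1/8$ with independent uniform signs. All of (H1)--(H3) hold, except that $A$ is not symmetric. Let $\abs{z}\leq1/8$. The matrix $J-z$ is triangular, so $\Phi(0,z)\leq\log(1/4)$. On the other hand, all but one of its singular values are at least $3/4$. Hence
\begin{equation}
\liminf_{n\to\infty}\bigl(\Phi(\eta,z)-\Phi(0,z)\bigr)\geq\log3
\label{h1}
\end{equation}
for every $\eta>0$, and the conclusion of Theorem~\ref{thm.finite} fails.

\subsection{Without randomness}
Let
$$
A=S\otimes\Pi+S^T\otimes\overline\Pi,\qquad
\Pi=\frac12\begin{pmatrix}1&-\ii\\\ii&1\end{pmatrix}.
$$
Here $\Pi$ is an orthogonal projection with $\Pi^T=\overline\Pi=I-\Pi$. So $A$ is a symmetric band matrix, and it is unitarily equivalent to $S\oplus S^T$. For $V=0$ all the eigenvalues are at the origin, and \eqref{h1} holds again.

Now let $b_x=\pm\eps$ with independent uniform signs, where $\eps>0$ is arbitrarily small. The matrix $A$ is a finite section of a unitary operator on $\ell^2(\bbZ)$ of period two, which becomes ergodic after a random shift. So Theorem~\ref{thm.main} applies. The Brown measure is supported on the spectrum \cite{Br}, and the spectrum of the infinite operator lies in the annulus $1-\eps\leq\abs{z}\leq1+\eps$. Thus, with probability tending to one, the random signs move all but $o(n)$ of the eigenvalues from the origin into any given neighbourhood of this annulus.

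\begin{thebibliography}{99}

\bibitem{AGKW}
M.~Aizenman, F.~Germinet, A.~Klein, S.~Warzel,
\emph{On Bernoulli decompositions for random variables, concentration bounds, and spectral localization},
Probab. Theory Related Fields \textbf{143} (2009), 219--238.

\bibitem{AM}
M.~Aizenman, S.~Molchanov,
\emph{Localization at large disorder and at extreme energies: an elementary derivation},
Comm. Math. Phys. \textbf{157} (1993), 245--278.

\bibitem{BMS}
M.~Beecken, J.~Mittmann, N.~Saxena,
\emph{Algebraic independence and blackbox identity testing},
Inform. and Comput. \textbf{222} (2013), 2--19.

\bibitem{BC}
C.~Bordenave, D.~Chafa\"{\i},
\emph{Around the circular law},
Probab. Surv. \textbf{9} (2012), 1--89.

\bibitem{BK}
J.~Bourgain, C.~Kenig,
\emph{On localization in the continuous Anderson--Bernoulli model in higher dimension},
Invent. Math. \textbf{161} (2005), 389--426.

\bibitem{Br}
L.~G.~Brown,
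\emph{Lidskii's theorem in the type II case},
in: Geometric methods in operator algebras (Kyoto, 1983), Pitman Res. Notes Math. Ser. \textbf{123}, 1986, 1--35.

\bibitem{DS}
J.~Ding, C.~Smart,
\emph{Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice},
Invent. Math. \textbf{219} (2020), 467--506.

\bibitem{GS}
D.~Giandinoto, B.~Shapiro,
\emph{Structured perturbations of tridiagonal twisted Toeplitz matrices},
arXiv:2604.20617.

\bibitem{Gi}
V.~L.~Girko,
\emph{Circular law},
Theory Probab. Appl. \textbf{29} (1985), 694--706.

\bibitem{GK}
I.~Ya.~Goldsheid, B.~A.~Khoruzhenko,
\emph{The Thouless formula for random non-Hermitian Jacobi matrices},
Israel J. Math. \textbf{148} (2005), 331--346.

\bibitem{GM}
I.~Ya.~Goldsheid, G.~A.~Margulis,
\emph{Lyapunov indices of a product of random matrices},
Russian Math. Surveys \textbf{44} (1989), no.~5, 11--71.

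\bibitem{HJ}
R.~A.~Horn, C.~R.~Johnson,
\emph{Matrix analysis}, 2nd ed., Cambridge University Press, 2013.

\bibitem{Im}
J.~Z.~Imbrie,
\emph{Localization and eigenvalue statistics for the lattice Schr\"odinger operator with discrete disorder},
Rev. Math. Phys. \textbf{33} (2021), 2150024.

\bibitem{JKS}
S.~Ji, J.~Koll\'ar, B.~Shiffman,
\emph{A global {\L}ojasiewicz inequality for algebraic varieties},
Trans. Amer. Math. Soc. \textbf{329} (1992), 813--818.

\bibitem{LZ}
L.~Li, L.~Zhang,
\emph{Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle},
Duke Math. J. \textbf{171} (2022), 327--415.

\bibitem{Mu}
D.~Mumford,
\emph{Algebraic geometry I: complex projective varieties}, Springer, 1976.

\bibitem{PF}
L.~Pastur, A.~Figotin,
\emph{Spectra of random and almost-periodic operators}, Springer, 1992.

\bibitem{PS}
A.~Pushnitski, F.~\v{S}tampach,
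\emph{An inverse spectral problem for non-self-adjoint Jacobi matrices},
Int. Math. Res. Not. IMRN \textbf{2024} (2024), 6106--6139.

\bibitem{Ra}
T.~Ransford,
\emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem{SSS}
A.~Sah, J.~Sahasrabudhe, M.~Sawhney,
\emph{The limiting spectral law for sparse iid matrices},
arXiv:2310.17635.

\bibitem{Sh}
B.~Shapiro,
\emph{The enigma of locally Toeplitz matrices. I. Discrete Schr\"odinger operators with complex potential},
arXiv:2611.09301.

\bibitem{Sn}
P.~\'Sniady,
\emph{Random regularization of Brown spectral measure},
J. Funct. Anal. \textbf{193} (2002), 291--313.

\bibitem{TV}
T.~Tao, V.~Vu,
\emph{Random matrices: universality of ESDs and the circular law}, with an appendix by M.~Krishnapur,
Ann. Probab. \textbf{38} (2010), 2023--2065.

\bibitem{WSW}
H.-Y.~Wang, F.~Song, Z.~Wang,
\emph{Amoeba formulation of non-Bloch band theory in arbitrary dimensions},
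Phys. Rev. X \textbf{14} (2024), 021011.

\bibitem{WWYZ}
X.~Wang, Z.~Wang, J.~You, Q.~Zhou,
\emph{Spectrum of Hatano--Nelson model with strictly ergodic potentials},
arXiv:2311.09899.

\bibitem{XXH}
Y.~Xiong, Z.-Y.~Xing, H.~Hu,
\emph{Non-Hermitian skin effect in arbitrary dimensions: non-Bloch band theory and classification},
arXiv:2407.01296.

\end{thebibliography}

\end{document}
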